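\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\Qur}{\breve{\Q}_p}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ccut}{C^{\mathrm{cut}}}

\title{Models of Curves with Wild Potentially Semistable Reduction}
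\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus at least $2$ over a $p$-adic field $K$. If $C$ becomes semistable over a tame extension, its regular model is assembled from the models of curves with potentially good reduction, joined by chains of rational curves. We show that wild ramification disturbs this description only within distance $2/(p-1)$ of the vertices of the semistable skeleton, whatever the genus, the field and the wild inertia group. All principal components of the minimal normal crossings model lie in this region. The curve can be cut over $K$ along every longer edge, and its model is recovered from those of the pieces. We also obtain a criterion for local solubility with the same absolute constant. The main input is that wild forms of annuli, in any dimension, become trivial after removing a collar of width $1/(p-1)$. This width is optimal.
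\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec::intro}

A curve over a local field has two distinguished models. The stable model exists after a field extension and controls the Galois representation. The minimal regular model with normal crossings exists over the ground field and controls the rational points and the N\'eron model. When the extension is tame, one passes from the first to the second by taking a quotient and resolving cyclic quotient singularities \cite{Vie77,Lor90,Hal10}. For hyperelliptic curves Faraggi and Nowell \cite{FN20} make this completely explicit, using the cluster pictures of \cite{DDMM}. They find that the special fibre is built from those of simpler curves with potentially good reduction, whose tails are joined into linking chains.

Much less is known about this passage when the extension is wild. Regular models can be computed from equations for hyperelliptic curves in odd residue characteristic \cite{Mus24} and for $\Delta_v$-regular curves \cite{Dok21}. The quotient singularities are studied in \cite{Lor14} and resolved in \cite{OW20} when the action is weakly ramified. These works show that the tame description breaks down: the regular model has principal components which do not come from the stable model. In this paper we bound the extent of the breakdown, for all curves and all $p$, and recover the tame description everywhere else.

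Let $K$ be a finite extension of $\Q_p$ or of $\Qur$, the completed maximal unramified extension of $\Q_p$. Write $k$ for its residue field and $G_K=\Gal(\Kbar/K)$. We normalise the valuation by $v(p)=1$ and put
$$c=\frac{1}{p-1}.$$
Let $C/K$ be a smooth, projective, geometrically connected curve of genus at least $2$. As in \cite{FN20}, an \emph{SNC model} is a regular model whose special fibre has normal crossings, where a component is allowed to cross itself.

\begin{definition}
\label{def::skeleton}
Write $\Cbar$ for the Berkovich space of $C$ over the completion of $\Kbar$. The \emph{skeleton} $\Sigma\subset\Cbar$ is the dual graph of the stable reduction, metrised so that a node $xy=a$ has length $v(a)$. Its set of \emph{vertices} $V$ consists of the usual vertices, together with the midpoint of every edge which is reversed by some element of $G_K$. An \emph{edge} is a connected component of $\Sigma\setminus V$. For a Galois orbit $X$ of edges we write $\ell_X$ for their length, $K_X$ for the field of definition of one of them, and $e_X$ for the absolute ramification index of $K_X$.
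\end{definition}

The set $V$ determines a semistable model $\Y$ over a finite extension of $K$. A component of a model of $C$ over $K$ determines a Galois orbit of points of $\Cbar$, so it has a well defined distance from $V$. It is \emph{principal} if it has positive genus or has at least three branches through nodes of the reduced special fibre. In the tame case every principal component of the minimal SNC model is at distance $0$ from $V$.

\begin{thm}[Principal components]
\label{thm::principal}
Suppose that $k$ is algebraically closed. Every principal component of the minimal SNC model of $C/K$ is at distance at most $2c$ from $V$.
\end{thm}

The bound depends on neither $C$ nor $K$. In particular it does not involve the order of the wild inertia group or the different of the extension over which $C$ is semistable. The next theorem produces the simpler curves out of which $C$ is built. In \cite{FN20} they are written down from the roots of a polynomial, and for a general wild curve their existence is not clear.

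\begin{thm}[Cutting along long edges]
\label{thm::cut}
Let $\E$ be a $G_K$-stable set of edges, all of length greater than $2c$. There is a smooth projective curve $\Ccut/K$, usually disconnected, with two marked closed points $P_X^+,P_X^-$ of residue field $K_X$ for each orbit $X\subseteq\E$, with the following property. Over $\Kbar$ it has a semistable model whose special fibre is, $G_K$-equivariantly, the normalisation of the special fibre of $\Y$ at the nodes in $\E$. The marked points reduce to the points above these nodes, and the other nodes keep their lengths.
\end{thm}

If every edge is longer than $2c$ and $\E$ contains them all, then every component of $\Ccut$ has potentially good reduction. In general we can arrange that $\Ccut$ has no edge longer than $2c$. A \emph{marked SNC model} of $\Ccut$ is an SNC model whose special fibre still has normal crossings after the closures of the marked points are added.

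\begin{thm}[Structure of SNC model]
\label{thm::structure}
Suppose that $k$ is algebraically closed and that $\ell_X>2c+2/e_X$ for every orbit $X\subseteq\E$. Then the special fibre of the minimal SNC model of $C$, with its genera and multiplicities, is obtained from that of a relatively minimal marked SNC model of $\Ccut$ as follows. For each $X$, join the components which meet $P_X^+$ and $P_X^-$ by a chain of $n_X$ rational curves of multiplicity $|X|$, where
$$n_X\geq e_X(\ell_X-2c)-3.$$
\end{thm}

Multiplicities are taken over $\OO_K$, and a chain of length $0$ is a transversal intersection. Edges with $2c<\ell_X\leq 2c+2/e_X$ give sloped chains, see Remark \ref{rem::small}.

\begin{eg}
Let $p=3$, $K=\breve{\Q}_3$, $m\geq3$, and
$$C:y^2=(x^3-3)\big((x-1)^3-3^{6m+1}\big).$$
The roots form two clusters, of depths $\frac56$ and $2m+\frac56$. So $\Sigma$ consists of two vertices of genus $1$ and one edge of length $m+\frac56$, and wild inertia acts non-trivially on both components. Near either cluster $C$ looks like $y^2=x^3-3$, which has Kodaira type II. The special fibre is shown in Figure \ref{fig::eg}: two copies of the SNC model of type II, with their multiplicity $1$ components joined by a chain of length $m-1$. The principal components are at distance $\frac14$ from $V$, and the components of the stable model do not appear at all.
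\end{eg}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[font=\small]
\draw[line width=0.5mm] (0,0)--(2.2,0); \node[left] at (0,0) {$6$};
\draw (0.4,0.2)--(0.4,-0.7) node[below]{$3$};
\draw (1,0.2)--(1,-0.7) node[below]{$2$};
\draw (1.9,0.2)--node[left]{$1$}(1.9,-0.9);
\draw (1.7,-0.7)--node[above]{$1$}(3,-0.7);
\node at (3.5,-0.7) {$\cdots$};
\draw (4,-0.7)--node[above]{$1$}(5.3,-0.7);
\draw (5.1,0.2)--node[right]{$1$}(5.1,-0.9);
\draw[line width=0.5mm] (4.8,0)--(7,0); \node[right] at (7,0) {$6$};
\draw (6,0.2)--(6,-0.7) node[below]{$2$};
\draw (6.6,0.2)--(6.6,-0.7) node[below]{$3$};
\end{tikzpicture}
\caption{$C:y^2=(x^3-3)((x-1)^3-3^{6m+1})$ over $\breve{\Q}_3$.}
\label{fig::eg}
\end{figure}

One use of regular models is to decide whether $C$ has a rational point. In the tame case a Galois-fixed smooth point of the special fibre of $\Y$ lifts to a point of $C(K)$. Hensel's lemma gives a wild version of this with a precision that grows with the different. In fact a fixed precision is enough.

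\begin{thm}[Local solubility]
\label{thm::points}
\leavevmode
\begin{enumerate}
\item $C(K)\neq\emptyset$ if and only if $G_K$ fixes a type $2$ point of $\Cbar$ at distance greater than $2c$ from $\Sigma$.
\item Let $q\in\OO_{\Kbar}$ be non-zero with $v(q)>2c$. If the smooth locus of $\Y$ has a $G_K$-fixed point over $\OO_{\Kbar}/q$, then $C$ has a $K$-point with the same reduction. For $p\geq5$ one can take $q=p$.
\item If $\ell_X>2c$ then the index of $C$ divides $|X|$. If $\ell_X>2c+1/e_X$ then $C(K_X)\neq\emptyset$.
\end{enumerate}
\end{thm}

All of these results come from the following theorem, which holds in any dimension. For an open convex set $\Omega\subseteq\R^n$, let $A_K(\Omega)$ be the $K$-analytic domain in $\mathbb{G}_m^n$ where $(v(t_1),\dots,v(t_n))\in\Omega$. For $n=1$ we call it a \emph{standard annulus}.

\begin{thm}[Wild forms]
\label{thm::forms}
Let $Z/K$ be a smooth variety of dimension $n$, let $L/K$ be a finite Galois extension, and let $\mathscr{Z}$ be a model of $Z_L$ to which the action of $\Gal(L/K)$ extends. Let $z$ be a closed point of the special fibre with completed local ring
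$$\OO_L[[t_0,\dots,t_n]]/(t_0\cdots t_n-a),\qquad v(a)>(n+1)c.$$
Suppose that $\Gal(L/K)$ fixes $z$ and each branch through it. Then the part of the formal fibre of $z$ where all $v(t_i)>c$ is isomorphic over $K$ to $A_K(\Omega)$, for an open simplex $\Omega$.
\end{thm}

For tame $L/K$ no collar has to be removed. Results of that kind are due to Ducros \cite{Duc13} for open polydiscs, and to Chapuis \cite{Cha17} and Fantini--Turchetti \cite{FT18} for annuli. Non-trivial wild forms of discs are studied by Schmidt \cite{Sch15}, and \cite{FT23} relates forms of discs and annuli to regular models. The idea that cocycles sufficiently close to the identity can be controlled goes back to Tate and Sen \cite{Sen80}. The constant $c$ comes from Le Borgne's sharp form \cite{LB10} of a theorem of Ax \cite{Ax70}. Example \ref{eg::sharp} shows that $c$ cannot be lowered in Theorem \ref{thm::forms}, and that no constant works in equal characteristic $p$.

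\begin{remark}
These theorems fall short of a complete wild analogue of \cite{FN20}. They reduce the problem to pointed curves all of whose edges are short, but they do not describe the models of those curves, nor which Galois actions occur on their reductions. We also do not know whether $2c$ is optimal in Theorem \ref{thm::principal} or Theorem \ref{thm::points}.
\end{remark}

The paper is organised as follows. Sections \ref{sec::ax} and \ref{sec::models} collect what we need on the theorem of Ax--Sen--Tate and on models. In Section \ref{sec::annuli} we prove Theorem \ref{thm::forms}, and in Section \ref{sec::discs} we deduce the corresponding statement for discs. Theorems \ref{thm::principal}--\ref{thm::structure} and \ref{thm::points} are proved in Section \ref{sec::main}.

\subsection{Notation}
Table \ref{tab::notation} lists the notation used throughout. We identify $C^{\an}$ with $\Cbar/G_K$. If $U\subset\Cbar$ is an open disc or annulus whose conjugates are equal to it or disjoint from it, and $F$ is its field of definition, then its image in $C^{\an}$ is the $F$-analytic space $U/G_F$.

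\begin{table}[ht]
\centering
\begin{tabular}{cl@{\qquad}cl}
$v$ & valuation with $v(p)=1$ & $c$ & $1/(p-1)$\\
$C^{\an}$ & Berkovich space of $C$ over $K$ & $\Cbar$ & geometric Berkovich space\\
$\Sigma$, $V$ & skeleton and its vertices & $\Y$ & semistable model given by $V$\\
$X$ & Galois orbit of edges & $\ell_X$ & their length\\
$K_X$ & field of definition of an edge & $e_X$ & ramification index of $K_X/\Q_p$
\end{tabular}
\caption{General notation.}
\label{tab::notation}
\end{table}

\section{Background - The Theorem of Ax--Sen--Tate}
\label{sec::ax}

An element which is almost fixed by Galois is close to the ground field. Ax \cite{Ax70} proved this with the constant $p/(p-1)^2$. The following sharp version is the main result of \cite{LB10}; see also \cite[Theorem~3]{Sen69}.

\begin{thm}
\label{thm::ax}
Let $x\in\Kbar$ and suppose that $v(\sigma x-x)\geq\gamma$ for all $\sigma\in G_K$. Then there is $y\in K$ with $v(x-y)\geq\gamma-c$.
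\end{thm}

The case of finite extensions of $\Q_p$ implies the case of finite extensions of $\Qur$. Indeed, such a $K$ is the completion of $K_0^{\mathrm{ur}}$ with $K_0/\Q_p$ finite, and by density we may take $x\in\overline{\Q}_p$. After enlarging $K_0$ by an unramified extension, $x$ has the same conjugates over $K_0$ as over $K$.

We will need $y$ to depend linearly on $x$. Let $L/K$ be a finite Galois extension with group $G$. Multiplying lifts of a basis of the residue field by powers of a uniformiser gives a $K$-basis $\varepsilon_1=1,\varepsilon_2,\dots,\varepsilon_d$ of $L$ such that
\begin{equation}
\label{eq::orth}
v\Big(\sum_i y_i\varepsilon_i\Big)=\min_i\,v(y_i\varepsilon_i)\qquad\text{for all }y_i\in K.
\end{equation}
Let $\Pi:L\to K$ be the first coordinate in this basis.

\begin{lemma}
\label{lem::proj}
For $x\in L$ we have $v(\Pi x)\geq v(x)$ and $v(x-\Pi x)\geq\min_{\sigma\in G}v(\sigma x-x)-c$.
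\end{lemma}
\begin{proof}
The first inequality follows from (\ref{eq::orth}). For the second, take $y$ as in Theorem \ref{thm::ax} and write $x-\Pi x=(x-y)-\Pi(x-y)$.
\end{proof}

\section{Background - Models}
\label{sec::models}

In this section $k$ is algebraically closed and $Y$ is a smooth projective curve over $K$, not necessarily geometrically connected.

\subsection{Vertex sets}
Normal models of $Y$ correspond bijectively to finite sets $S$ of type $2$ points of $Y^{\an}$ which meet every connected component. The points of $S$ are the components of the special fibre. The residue field and the ramification index of a point give the function field and the multiplicity of the component. The closed points of the special fibre correspond to the connected components of $Y^{\an}\setminus S$, which are their formal fibres. The completed local ring at a closed point is the ring of functions bounded by $1$ on its formal fibre. See \cite[\S4]{FT23} and \cite{Mar17}.

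We call $S$ an \emph{SNC set} if its model is SNC. This is a condition on the completed local rings, so it depends only on the components of $Y^{\an}\setminus S$ as $K$-analytic spaces. By resolution of singularities, every finite set of type $2$ points lies in an SNC set. The \emph{valence} of a component is its number of branches through nodes of the reduced special fibre.

Every SNC model of $C$ is obtained from the minimal one by blowing up closed points, and the minimal one is the only SNC model with no exceptional curve of valence at most $2$ (cf.\ \cite[\S9.3.4]{Liu02}). Blowing up does not lower the valence. Hence a principal component of the minimal SNC model is principal in every SNC model.

\begin{lemma}
\label{lem::surgery}
Let $S\subset Y^{\an}$ and $S'\subset Y'^{\an}$ be SNC sets. Let $U\subset Y^{\an}$ and $U'\subset Y'^{\an}$ be open sets with non-empty boundaries contained in $S$ and $S'$, and let $U\cong U'$ be an isomorphism over $K$. If $Y$ is connected, then $(S\setminus U)\cup(S'\cap U')$ is an SNC set of $Y$. Its points in $U$ have the same genus, multiplicity and valence as they have in $S'$.
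\end{lemma}
\begin{proof}
A component of the complement of the new set is either a component of $Y^{\an}\setminus S$ outside $U$, or a component of $Y'^{\an}\setminus S'$ inside $U'$. All components adjacent to a point of $U$ are of the second kind.
\end{proof}

\subsection{Models of the projective line}

\begin{lemma}
\label{lem::line}
Let $F/K$ be finite. Let $U'\subset\PP^{1,\an}_F$ be either a standard annulus $A_F((a,b))$ with $a,b\in\Q$, or the image of a $G_F$-stable open disc in $\A^1$ of rational radius. There is an SNC set containing the boundary of $U'$ none of whose points in $U'$ is principal.
\end{lemma}
\begin{proof}
All components in what follows are rational. For the annulus, start from the chain of lines whose vertices are the circles $v(t)=j/e(F/\Q_p)$, for $j$ in a large range of integers. Blow up nodes until the circles $v(t)=a$ and $v(t)=b$ appear. The special fibre is still a chain.

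For the disc, let $x$ be its boundary point. Start from a smooth model whose vertex $x_0$ is outside the closure of $U'$. Blow up the centre of $x$ repeatedly until $x$ is a component \cite[Theorem~8.3.26]{Liu02}. We claim that at each stage the last exceptional curve $E$, and every vertex separated from $x_0$ by $E$ in the dual graph, has valence at most $2$. The next centre lies on $E$. If it is not a node, the new curve has valence $1$ and separates nothing from $x_0$. If it is a node, no old valence changes, and the new curve separates from $x_0$ at most $E$ and the vertices beyond $E$. This proves the claim by induction. At the last stage $E=x$, and $x$ separates $U'$ from $x_0$.
\end{proof}

\section{Forms of Annuli (The Key Case)}
\label{sec::annuli}

Let $L/K$ be a finite Galois extension with group $G$, and let $\Omega\subseteq\R^n$ be non-empty, open and convex. The ring $B$ of functions on $A_L(\Omega)$ consists of the series $f=\sum_{m\in\Z^n}b_mt^m$ such that $v(b_m)+\langle m,r\rangle\to\infty$ for all $r\in\Omega$. It is complete for the family of valuations
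$$v_r(f)=\min_m\big(v(b_m)+\langle m,r\rangle\big),\qquad r\in\Omega.$$
If $A$ is a $K$-analytic space with $A_L\cong A_L(\Omega)$, then $G$ acts continuously and semilinearly on $B$, and $B^G$ is the ring of functions on $A$. Galois descent gives
\begin{equation}
\label{eq::descent}
B=\varepsilon_1B^G\oplus\dots\oplus\varepsilon_dB^G .
\end{equation}

\begin{prop}
\label{prop::key}
Suppose that for all $\sigma\in G$ and all $j$ we have
$$\sigma(t_j)=\alpha_{\sigma,j}\,t_j\,(1+h_{\sigma,j}),\qquad\alpha_{\sigma,j}\in\OO_L^\times,\qquad v_r(h_{\sigma,j})>c\ \text{ for all }r\in\Omega.$$
Then there are $T_1,\dots,T_n\in B^G$ of the form $T_j=\beta_jt_j(1+\psi_j)$, with $\beta_j\in L^\times$ and $v_r(\psi_j)>0$ for all $r\in\Omega$. They define an isomorphism $A\cong A_K(\Omega')$ over $K$, where $\Omega'$ is a translate of $\Omega$.
\end{prop}

Averaging $t_j$ over $G$ would lose the different of $L/K$. We argue in the other direction: every invariant function is close to a series with coefficients in $K$, and by (\ref{eq::descent}) there are enough invariant functions to reach every such series.

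\begin{proof}
Put $\gamma(r)=\min_{\sigma,j}v_r(h_{\sigma,j})>c$. For $f=\sum b_mt^m$ we have
\begin{equation}
\label{eq::near}
v_r\Big(\sigma(f)-\sum_m\sigma(b_m)\alpha_\sigma^mt^m\Big)\geq v_r(f)+\gamma(r).
\end{equation}

\emph{Step 1: removing the constants $\alpha_{\sigma,j}$.} Let $M$ be the group of monomials $\beta t^m$, with $\beta\in L^\times$, such that
$$v\big(\sigma(\beta)\alpha_\sigma^m/\beta-1\big)>c\qquad\text{for all }\sigma\in G.$$
By Theorem \ref{thm::ax}, a constant in $M$ lies in $K^\times(1+\mathfrak{m}_L)$. So the coefficients of two elements of $M$ with the same exponent agree up to $K^\times(1+\mathfrak{m}_L)$.

Choose $r\in\Omega$ with $1,r_1,\dots,r_n$ linearly independent over $\Q$. Every non-zero $f\in B$ has a unique monomial of least valuation $v_r$, its leading monomial, whose exponent is determined by $v_r(f)$. If $f\in B^G$, comparing coefficients in (\ref{eq::near}) shows that its leading monomial lies in $M$.

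Write $t_j=\sum_i\varepsilon_if_i$ with $f_i\in B^G$, and let $I$ be the set of $i$ for which $v_r(\varepsilon_if_i)$ is least. The leading monomials of the $f_i$ with $i\in I$ have a common exponent $m$. Their coefficients therefore have the form $\beta y_iu_i$, with $\beta\in L^\times$, $y_i\in K^\times$ and $u_i\in1+\mathfrak{m}_L$. By (\ref{eq::orth}) there is no cancellation in $\sum_{i\in I}\varepsilon_iy_iu_i$. So $m$ is the leading exponent of $t_j$, and $M$ contains an element $\beta_jt_j$.

Replace $t_j$ by $\beta_jt_j$, which translates $\Omega$. The hypothesis now holds with all $\alpha_{\sigma,j}=1$, for new $h_{\sigma,j}$ and a new function $\gamma>c$.

\emph{Step 2: projecting the coefficients.} Let $B_0\subset B$ consist of the series with coefficients in $K$, and apply $\Pi$ coefficientwise to get $\Pi:B\to B_0$. Let $r\in\Omega$ be arbitrary. If $f=\sum b_mt^m\in B^G$ then (\ref{eq::near}) gives $v(\sigma b_m-b_m)+\langle m,r\rangle\geq v_r(f)+\gamma(r)$ for all $m$ and $\sigma$. By Lemma \ref{lem::proj},
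\begin{equation}
\label{eq::close}
v_r(f-\Pi f)\geq v_r(f)+\gamma(r)-c .
\end{equation}
In particular $v_r(\Pi f)=v_r(f)$.

Let $P:B\to B$ be the $L$-linear extension of $\Pi|_{B^G}$. For $f=\sum\varepsilon_if_i$ with $f_i\in B^G$ we have $Pf=\sum\varepsilon_i\Pi f_i$. By (\ref{eq::orth}),
$$v_r(Pf)=\min_iv_r(\varepsilon_i\Pi f_i)=\min_iv_r(\varepsilon_if_i).$$
Hence (\ref{eq::close}) gives $v_r(f-Pf)\geq v_r(Pf)+\gamma(r)-c$. It follows that $v_r(Pf)=v_r(f)$, and that $1-P$ raises $v_r$ by at least $\gamma(r)-c>0$. So $\sum_{i\geq0}(1-P)^if$ converges in $B$ for every $f$, and $P$ is bijective. As $P$ is obtained from $\Pi:B^G\to B_0$ by extending scalars to $L$, this map is bijective too.

\emph{Step 3: the coordinates.} Let $T_j\in B^G$ satisfy $\Pi T_j=t_j$. By (\ref{eq::close}), $T_j=t_j(1+\psi_j)$ with $v_r(\psi_j)>0$ on $\Omega$. Over a compact rational polytope in $\Omega$ the $\psi_j$ have supremum norm less than $1$. The substitution $t_j\mapsto T_j$ then differs from the identity of the affinoid algebra by an operator of norm less than $1$, so it is an automorphism. Thus the $K$-morphism $(T_1,\dots,T_n):A\to A_K(\Omega)$ is an isomorphism over $L$, and hence over $K$.
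\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::forms}]
The completed local ring is normal, and the divisor of $t_j$ is a multiple of one branch. So $\sigma(t_j)/t_j$ is a unit, and can be written as $\alpha(1+h)$ with $\alpha\in\OO_L^\times$ and $h\in(t_0,\dots,t_n)$. At every point of the formal fibre, $v(h)\geq\min_iv(t_i)$. The locus where all $v(t_i)>c$ is Galois stable, and $t_1,\dots,t_n$ identify it with $A_L(\Omega)$ for a non-empty open simplex $\Omega$. Now apply Proposition \ref{prop::key}.
\end{proof}

The points of $\Cbar$ which retract to an edge of length $\ell$ form an annulus $0<v(t)<\ell$. Its \emph{core} is the part $c<v(t)<\ell-c$. By the definition of $V$, the stabiliser of an edge fixes both its ends. So the case $n=1$ of Theorem \ref{thm::forms}, applied over $K_X$, gives the following.

\begin{cor}
\label{cor::core}
If $\ell_X>2c$, the image in $C^{\an}$ of the cores of the edges in $X$ is a standard annulus $a<v(T)<b$ over $K_X$, with $a,b\in\Q$ and $b-a=\ell_X-2c$.
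\end{cor}

The next lemma gives a necessary condition for an annulus in the line to be standard.

\begin{lemma}
\label{lem::centre}
Let $F/K$ be finite and let $A=\{\alpha<v(x-\xi)<\beta\}$ be an annulus in $\A^1$, with $\xi\in\Kbar$, such that $G_F$ preserves $A$ and its ends. If $A/G_F$ is a standard annulus over $F$, then the disc $v(x-\xi)>\alpha$ contains a point of $F$.
\end{lemma}
\begin{proof}
Choose an irrational $r\in(\alpha,\beta)$, and write $v_r$ for the valuation at the point of radius $r$ around $\xi$. If $T$ is a standard coordinate then $v_r(T)\in\pm r+\Q$. Since $F(x)$ is dense in the completed residue field at this point, some $f\in F(x)$ has $v_r(f)=v_r(T)$. The coefficient of $r$ in $v_r(f)$ counts the zeros minus the poles of $f$ in the Galois stable disc $v(x-\xi)\geq r$. So this disc contains a Galois orbit of size prime to $p$. The mean of that orbit lies in the disc and in $F$.
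\end{proof}

\begin{eg}
\label{eg::sharp}
Let $K=\Qur$, $\xi=p^{1/p}$, and let $u\in\OO_K^\times$ with $u\not\equiv1\bmod p$. The discs $v(x-\xi)\geq\frac1p+c$ and $v(x-u\xi)\geq\frac1p+c$ are Galois stable. Their complement $A$ in $\PP^1$ is an annulus of length $2c$. Every point $x$ with $v(x-\xi)>\frac1p$ or $v(x-u\xi)>\frac1p$ has valuation $\frac1p$. By Lemma \ref{lem::centre}, no open interval of the skeleton of $A$ gives a standard annulus, over $K$ or over any tame extension. Since $A$ is the formal fibre of a node with $v(a)=2c$, the constant in Theorem \ref{thm::forms} is optimal.

For $p$ odd and $u=-1$ this annulus occurs as an edge of the hyperelliptic curve
$$y^2=\big((x^p-p)^2-p^6\big)\big((x^p+p)^2-p^6\big).$$
Indeed, each of the two discs is the smallest one containing a cluster of $p$ twins, and the double cover splits over $A$.

Over $k((\pi))$, take for $\xi$ a root of $x^p-x=\pi^{-m}$ with $p\nmid m$, and use the discs $v(x-\xi)\geq0$ and $v(x-u\xi)\geq0$. The same argument gives annuli of length $2m\,v(\pi)/p$ with no standard part, and $m$ is arbitrary.
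\end{eg}

\section{Forms of Discs}
\label{sec::discs}

We now turn to the points off the skeleton. Each connected component of $\Cbar\setminus\Sigma$ is an open disc, attached at a single point of $\Sigma$.

\begin{prop}
\label{prop::disc}
Let $x\in\Cbar\setminus\Sigma$ be a type $2$ point, fixed by $G_F$ for a finite extension $F/K$. Let $\rho$ be the point of $\Sigma$ nearest to $x$, let $\delta$ be the distance from $x$ to $\rho$, and let $s$ be the distance from $\rho$ to $V$. Suppose that $\delta>c$ and $s+\delta>2c$. Then $x$ lies in a $G_F$-stable open disc $D\subset\Cbar\setminus\Sigma$ such that $D/G_F$ is isomorphic over $F$ to an open disc around $0$ in $\A^1_F$.
\end{prop}
\begin{proof}
The component of $\Cbar\setminus\Sigma$ containing $x$ is $G_F$-stable. Over a large Galois extension $L/F$ it has a coordinate $w$ in which it is the disc $v(w)>0$ and $x$ is the point given by $v(w)\geq\delta$. For $\sigma\in\Gal(L/F)$,
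$$\sigma(w)=b_0+b_1w+b_2w^2+\cdots,\qquad b_j\in\OO_L,\quad v(b_0)\geq\delta,\quad v(b_1)=0.$$

We can choose $w$ so that moreover $v(b_j)\geq s$ for $j\geq2$. There is nothing to prove if $s=0$. Otherwise $\rho$ lies on an edge, with coordinate $t$. As in the proof of Theorem \ref{thm::forms}, $\sigma(t)=\alpha t(1+h)$ with $v(h)\geq s$ on the circle through $\rho$. Take $w=t/\tau-1$ for a suitable $\tau\in L$. Then $h$ is a power series in $w$ whose coefficients have valuation at least $s$, and $\sigma(w)=\alpha'(1+w)(1+h)-1$ for a unit $\alpha'$, as required.

It follows that $\sigma(w)=b_1w(1+h')$ with $v_r(h')\geq\min(\delta-r,\,s+r)$. This exceeds $c$ on the interval
$$(r_1,r_2)=\big(\max(0,c-s),\ \delta-c\big),$$
which is non-empty by hypothesis. By Proposition \ref{prop::key}, the annulus $A=\{r_1<v(w)<r_2\}$ is a standard annulus $a<v(T)<b$ over $F$, with $v(T)-v(w)$ constant.

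Let $D=\{v(w)>r_1\}$. Glue the disc $\{v(T)<b\}\subset\PP^1_F$, which contains $T=\infty$, to $D/G_F$ along $A/G_F$. We get a smooth proper analytic curve, which is algebraic \cite[Th\'eor\`eme~3.7.2]{Duc}. Geometrically it is a union of two discs with no loop and no point of positive genus, so it has genus $0$. It has the $F$-point $T=\infty$, so it is $\PP^1_F$, and $D$ is a Galois stable disc in $\A^1$. By Lemma \ref{lem::centre}, $D$ contains a point of $F$, which we move to $0$.
\end{proof}

\section{Main Theorems}
\label{sec::main}

\subsection{Rational points}

\begin{proof}[Proof of Theorem \ref{thm::points}]
(1) If $P\in C(K)$, the path from $P$ to $\Sigma$ has infinite length and is fixed pointwise by $G_K$. Conversely, a fixed type $2$ point with $\delta>2c$ satisfies the hypotheses of Proposition \ref{prop::disc} with $F=K$, and the disc $D$ contains a $K$-point.

(2) The lifts of a point of the smooth locus over $\OO_{\Kbar}/q$ form a closed disc of radius $v(q)$ in a formal fibre. If the point is fixed then so is the type $2$ point given by this disc, and it is at distance $v(q)$ from $\Sigma$. The $K$-point found in (1) lies in the same formal fibre.

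(3) The annulus of Corollary \ref{cor::core} has a point over every finite extension $F/K_X$ whose value group meets $(a,b)$. This includes all totally ramified extensions of sufficiently large degree, so the index divides $[K_X:K]=|X|$. It includes $K_X$ itself if $b-a>1/e_X$.
\end{proof}

\subsection{Principal components}

\begin{proof}[Proof of Theorem \ref{thm::principal}]
Let $\eta\in C^{\an}$ be a type $2$ point with a lift $\overline{\eta}\in\Cbar$ at distance greater than $2c$ from $V$. Let $\rho$ be the point of $\Sigma$ nearest to $\overline{\eta}$, at distance $s$ from $V$. We first find an open neighbourhood $U$ of $\eta$, bounded by type $2$ points, which is isomorphic to one of the sets $U'$ of Lemma \ref{lem::line}.

If $s>c$ then $\overline{\eta}$ lies in the core of an edge, and we use Corollary \ref{cor::core}. If $s\leq c$ then $\overline{\eta}$ is at distance greater than $2c-s\geq c$ from $\rho$. Choose a type $2$ point $x$ strictly between $\rho$ and $\overline{\eta}$, still at distance greater than $2c-s$ from $\rho$. Let $D'$ be the open disc with boundary $x$ which contains $\overline{\eta}$, and let $F$ be its field of definition. Then $G_F$ fixes $x$, and Proposition \ref{prop::disc} identifies $D'$ equivariantly with a $G_F$-stable disc in $\A^1$. The other conjugates of $D'$ are disjoint from it, so we can take $U=D'/G_F$.

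Choose an SNC set of $C$ containing the boundary of $U$. By Lemmas \ref{lem::surgery} and \ref{lem::line} we can change it inside $U$ so that it has no principal point in $U$. So $\eta$ is not a principal component of the resulting model, and hence not of the minimal one.
\end{proof}

\subsection{Cutting the curve}
We cap off the ends of annuli with discs, as is usual for wide open spaces (cf.\ \cite[\S2]{CM10}). Corollary \ref{cor::core} is what allows this to be done over $K$.

\begin{proof}[Proof of Theorem \ref{thm::cut}]
For each orbit $X\subseteq\E$, identify its core with $a<v(T)<b$ over $K_X$, and take disjoint copies of the discs
$$D_X^+=\{v(T)>a\},\qquad D_X^-=\{v(T)<b\}$$
in $\PP^1_{K_X}$. Choose $a<a'<b'<b$ and remove $a'\leq v(T)\leq b'$ from $C^{\an}$. Glue in $D_X^+$ along $a<v(T)<a'$, and $D_X^-$ along $b'<v(T)<b$. The result is a smooth proper $K$-analytic curve, so it is the analytification of a smooth projective curve $\Ccut$. Let $P_X^+\in D_X^+$ be the point $T=0$, and let $P_X^-\in D_X^-$ be the point $T=\infty$.

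Geometrically, the annulus of an edge in $\E$ has been replaced by two spaces, each an open annulus with a disc glued to one end. Each of them is an open disc: capping its other end gives a curve of genus $0$, in which it is the complement of a closed disc. Nothing else has changed. So $V$ is a semistable vertex set of $\Ccut$ in the sense of \cite{BPR13}, with skeleton $\Sigma\setminus\bigcup\E$.

By \cite[\S4]{BPR13} it defines a semistable model, whose components have the residue fields of the points of $V$ as function fields and whose nodes are the remaining annuli. A neighbourhood of $V$ is unchanged over $K$, so the Galois action on these is the same as for $C$. The two branches at a node in $\E$ have become smooth points, and their formal fibres contain the marked points.
\end{proof}

\subsection{The special fibre of the minimal SNC model}
A marked SNC model is \emph{relatively minimal} if no component can be blown down to give another marked SNC model.

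\begin{proof}[Proof of Theorem \ref{thm::structure}]
Keep the notation of the last proof. For each $X$, let $r_1<\dots<r_N$ be the elements of $\frac{1}{e_X}\Z$ in $(a,b)$. We have $N\geq e_X(\ell_X-2c)-1$, and so $N\geq2$. Write $\eta_i$ for the type $2$ point of the circle $v(T)=r_i$. The discs
$$U_X^+=\{v(T)>r_1\}\subset D_X^+,\qquad U_X^-=\{v(T)<r_N\}\subset D_X^-$$
have boundaries $\eta_1$ and $\eta_N$. The functions bounded by $1$ on either form a ring $\OO_{K_X}[[z]]$, and the marked point is $z=0$.

Choose an SNC set of $\Ccut$ containing all these boundary points, and delete its points in the discs $U_X^\pm$. This gives a marked SNC model $\X'$, in which $P_X^+$ meets $\eta_1$ and $P_X^-$ meets $\eta_N$. Blow it down to a relatively minimal marked SNC model $\X^{\mathrm{cut}}$.

In the sequence of blow ups from $\X^{\mathrm{cut}}$ to $\X'$, the component met by a marked point changes only when we blow up the reduction of that point. So $\eta_1$ is reached from $\X^{\mathrm{cut}}$ by blowing up the reduction of $P_X^+$ some number $j^+\geq0$ of times. Similarly $\eta_N$ is reached after $j^-\geq0$ blow ups at $P_X^-$. Let $\X''$ be the model obtained by doing only these blow ups. It is $\X^{\mathrm{cut}}$ with tails of lengths $j^\pm$ added, and all components of these tails have multiplicity $[K_X:K]=|X|$. It is dominated by $\X'$, so its vertex set $S''$ avoids the discs $U_X^\pm$.

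By construction, the complement of the discs $U_X^\pm$ in $(\Ccut)^{\an}$ is the complement of the annuli $r_1<v(T)<r_N$ in $C^{\an}$. Let $S\subset C^{\an}$ consist of $S''$ and the points $\eta_2,\dots,\eta_{N-1}$ for every $X$. A component of $C^{\an}\setminus S$ is either a formal fibre of $\X''$ or lies in one of the annuli. In the second case its ring is $\OO_{K_X}[[z]]$ or $\OO_{K_X}[[z,z']]/(zz'-\varpi)$, with $\varpi$ a uniformiser of $K_X$. So $S$ defines an SNC model $\X$ of $C$. Its special fibre is as described in the theorem, with
$$n_X=j^++j^-+N-2 .$$

It remains to show that $\X$ is minimal. Suppose that $E$ is an exceptional curve of $\X$ of valence at most $2$. The self-intersection of a smooth component is minus the sum of the multiplicities of its neighbours, divided by its own multiplicity. So the curves in the new chains have self-intersection $-2$, and $E$ comes from $\X^{\mathrm{cut}}$. If it meets $m$ marked points there, its self-intersection in $\X^{\mathrm{cut}}$ is $m-1$.

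If $m=0$ this contradicts the relative minimality of $\X^{\mathrm{cut}}$. If $m\geq1$ then $m=1$ and $E$ is a whole connected component of the special fibre, because the intersection form is negative semidefinite. By adjunction the corresponding component of $\Ccut$ has genus $0$, and $E$ has multiplicity $1$ over its field of constants. So geometrically this component is a line with a single marked point. But $2g-2$ plus the number of marked points is the sum, over its vertices $x\in V$, of $2g(x)-2$ plus the valence of $x$ in $\Sigma$. Every term of this sum is non-negative, which is a contradiction.
\end{proof}

\begin{remark}[Small distances]
\label{rem::small}
If only $\ell_X>2c$, take any rational numbers $a<r<r'<b$ in place of $r_1$ and $r_N$. Choose an SNC set of $\Ccut$ containing the circles $v(T)=r$ of $D_X^+$ and $v(T)=r'$ of $D_X^-$, and discard its points beyond them. Fill in $r<v(T)<r'$ with the chain from Lemma \ref{lem::line}. The same comparison of formal fibres shows that this is an SNC model of $C$, though perhaps not the minimal one. The circle $v(T)=t$ has multiplicity $|X|$ times the denominator of $e_Xt$, so the new chain is a sloped chain as in \cite{FN20}.
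\end{remark}

\end{document}
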